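\documentclass[a4paper,oneside,leqno,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*),itemsep=2pt}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Cy}{\mathbf{C}}
\newcommand{\IV}{\mathbf{IV}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\cnt}[1]{\mathscr{C}^{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\A}{\mathcal{A}}
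\newcommand{\restrict}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Almost Everywhere Regularity\\ for Anisotropic Stationary Integral Varifolds\\ in Three-Dimensional Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a $2$-dimensional integral varifold in an open subset of $\R^3$, or in a three-manifold, which is stationary for a smooth even elliptic integrand $F$. We prove that, near $\HM^2$ almost every point of its support, $V$ is an integer multiple of a smooth embedded $F$-minimal surface. Nothing is assumed about multiplicity, orientability or stability, and $F$ need not be close to the area integrand. For hypersurfaces of any dimension we prove that the support is almost everywhere flat of infinite order. The main new tool is an estimate showing that the necks joining different sheets are negligible compared with the tilt they create in any prescribed direction. It yields a Carleman inequality for varifolds without any use of a monotonicity formula.
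\end{abstract}

\section{Introduction}

By Allard's theorem \cite{All72}, a stationary integral varifold is smooth near each point of density one, and near each point of a dense open subset of its support. The theorem does not say whether the remaining points can have positive measure. The difficulty lies at points where the tangent plane has multiplicity $Q\ge2$, because nearby several sheets may be joined by many small necks. If the mean curvature is merely bounded, the singular set can indeed have positive measure, and what survives are the second order results of Sch\"atzle \cite{Sch} and Menne \cite{Men}. For stationary varifolds almost everywhere regularity was a long-standing conjecture; cf.\ \cite[Conjectures 1.2 and 1.3]{BDD}. Brena, De Lellis and Franceschini \cite{BDF} proved flatness of infinite order, and Hirsch and Spolaor settled the cases of two-valued Lipschitz graphs \cite{HS2} and of codimension-one currents of density at most two \cite{HS3}. A proof of the conjecture for the area integrand in Euclidean spaces and round spheres is given in the recent preprint \cite{OA1}; see also \cite{OA2}.

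Much less is known for elliptic integrands other than area, for which there is no monotonicity formula; cf.\ \cite{All74}. Allard \cite{All86} proved a regularity theorem for hypersurfaces near a plane of multiplicity one, under an assumption that takes the place of a lower density bound. Rectifiability was obtained by De Philippis, De Rosa and Ghiraldin \cite{DDG}, and partial regularity of Lipschitz graphs by De Rosa and Tione \cite{DT}. Kolasi\'nski and Santilli \cite{KS} showed that a support of locally finite measure and bounded anisotropic mean curvature is almost everywhere quadratically flat. They deduced that Allard's theorem applies at almost every point of density one; see also \cite{KS2}. Following work of De Philippis and Pigati \cite{DP}, the anisotropic Michael--Simon inequality was then established by Firester and Tsiamis \cite{FT} and by De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. It supplies the missing density bound, and it led to an $\varepsilon$-regularity theorem in every codimension \cite{DFT}. All these regularity theorems concern points of density one.

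Here we treat points of arbitrary density. By an \emph{elliptic integrand} on an open set $\Omega\subseteq\R^{n+1}$ we mean a function $F:\Omega\times\R^{n+1}\to\R$, of class $\cnt{\infty}$ on $\Omega\times(\R^{n+1}\setminus\{0\})$, such that each $F(X,\cdot)$ is a uniformly convex norm. Its first variation $\delta_F$ is recalled in \ref{p:variation}. A point of $\spt\|V\|$ is \emph{regular} if near it $V$ is a constant integer multiple of a smooth embedded hypersurface. The other points of $\spt\|V\|$ form the relatively closed set $\sing V$. We call $X_0$ a \emph{Lebesgue point} of an integral $n$-varifold $V$ with multiplicity function $\theta$ if, for some positive integer $Q$, the magnifications of $V$ about $X_0$ converge to a hyperplane of multiplicity $Q$ and
\[
 \lim_{r\to0^+} r^{-n}\,\|V\|\bigl(\U(X_0,r)\cap\{\theta<Q\}\bigr)=0 .
\]
By rectifiability and the differentiation theorem, $\|V\|$ almost all points are Lebesgue points.

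\begin{theorem}[Regularity]\label{t:main}
Suppose
\begin{gather*}
 \Omega\subseteq\R^3\text{ is open},\qquad F\text{ is an elliptic integrand on }\Omega,\\
 V\in\IV_2(\Omega),\qquad \delta_FV=0 .
\end{gather*}
Then every Lebesgue point of $V$ is regular, and $\HM^2(\sing V)=0$.
\end{theorem}

The class of elliptic integrands is invariant under diffeomorphisms, so the theorem may be applied in charts.

\begin{corollary}
Suppose $M$ is a smooth Riemannian three-manifold and $V$ is an integral $2$-varifold in $M$ which is stationary for an elliptic integrand on $M$, for instance for the Riemannian area. Then $\HM^2(\sing V)=0$.
\end{corollary}

Part of the argument works in every dimension. For stationary integral varifolds it improves the quadratic flatness of \cite{KS} to the anisotropic counterpart of \cite[Theorem 1.3]{BDF}.

\begin{theorem}[Flatness of infinite order]\label{t:flat}
Suppose
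\begin{gather*}
 n\ge2,\qquad \Omega\subseteq\R^{n+1}\text{ is open},\qquad F\text{ is an elliptic integrand on }\Omega,\\
 V\in\IV_n(\Omega),\qquad \delta_FV=0 .
\end{gather*}
Then $\HM^n$ almost every $X_0\in\spt\|V\|$ is a Lebesgue point, and through every Lebesgue point $X_0$ passes a smooth hypersurface $\Sigma$ such that, for every positive integer $l$,
\[
 \sup\bigl\{\dist(X,\Sigma):X\in\spt\|V\|\cap\U(X_0,r)\bigr\}=O(r^l)\qquad\text{as }r\to0^+ .
\]
\end{theorem}

Passing from \ref{t:flat} to \ref{t:main} is a problem of unique continuation. Suppose $V$ lies within distance $h$ of an $F$-minimal graph, and let $p$ denote its tilt relative to that graph. Stationarity gives the identities behind Almgren's frequency function \cite{Alm}, up to an error measure $q$ which consists of $|p|^3$ and of the deviation of the number of sheets from $Q$. An error of order $h^{2+\gamma}$ would be harmless, but a single catenoidal neck already contributes about $h^2/\log^2h$. In \cite{OA1} this is overcome by a one-sided comparison between projected mass and tilt, which shows that for the area integrand the error essentially has a favourable sign. For a general integrand the relevant tilt tensor is neither symmetric nor non-negative, and we see no reason to expect a sign.

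We estimate $q$ in absolute value instead. A neck in a surface has a long logarithmic tail, which carries much more energy than the neck and is tilted in all directions. Accordingly, we show in \ref{t:necks} that for each $\varepsilon>0$ there is $\gamma>0$ such that
\begin{equation}\label{e:intro}
 \int\zeta\ud q\le\varepsilon\int\zeta\,(p\cdot\omega)^2|p|^{\gamma}+h^{2+\gamma/5}
\end{equation}
for Lipschitz weights $\zeta\ge0$ and every slowly varying field of directions $\omega$. We take $\omega$ to be the radial direction. Because of the factor $|p|^\gamma$, the integral on the right is then controlled by the square term which one usually discards in the proof of a Carleman inequality. The outcome is a three-circle inequality with an almost sharp exponent, \ref{t:three}, and this rules out flatness of infinite order at a singular point.

Several ingredients are taken from earlier work. The strong constancy lemma and its combination with integrality come from \cite{All86}; related estimates on the number of sheets appear in \cite{BDD,OA1}. The correction of the reference graph by a Jacobi field follows \cite{BDF}. It is also used in \cite{OA1}, as is the fact that sheets with small mean height can separate only where the multiplicity drops. The proof of \eqref{e:intro} contains a borderline form of Gehring's argument \cite{Geh}; for higher integrability in the linear two-dimensional problem see \cite{HS1}. The vector field in the Carleman estimate is that of Garofalo and Lin \cite{GL}. The only recent result on which the proofs depend is the inequality of \cite{DGPR} stated in \ref{t:DGPR}.

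\begin{remark}
Stationarity cannot be weakened to bounded mean curvature in \ref{t:main}. To see this, take the union of a plane and the graph over it of a smooth function whose zero set is nowhere dense and has positive measure. We do not know whether \ref{t:main} holds for hypersurfaces of dimension $n\ge3$. There the product of a small catenoid with $\R^{n-2}$ violates \eqref{e:intro}.
\end{remark}

\section{Preliminaries}

\subsection*{Notation}

\begin{para}
Throughout $n\ge2$. Points of $\R^{n+1}$ are written $X=(x,y)\in\R^n\times\R$, and $e=(0,1)$. The open ball with centre $x$ and radius $s$ is $\U(x,s)$. For $x\in\R^n$ we put $\Cy(x,s)=\U(x,s)\times\R$, and we abbreviate $\U_s=\U(0,s)\subseteq\R^n$ and $\Cy_s=\Cy(0,s)$. We fix a radial function $0\le\varrho\in\cnt{\infty}_c(\U_1)$ of integral one which is positive on the closure of $\U_{1/2}$, and set $\varrho_s=s^{-n}\varrho(\cdot/s)$. For varifolds we refer to \cite{All72,Sim}, and for Schauder theory to \cite{GT}.
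\end{para}

\subsection*{Anisotropic first variation and density bounds}

\begin{para}\label{p:variation}
Uniform convexity of a norm $\phi$ means that $\D^2\phi(\nu)$ is positive definite on $\nu^\perp$ for $\nu\ne0$. For $V\in\IV_n(\Omega)$ with unit normal $\nu$ and for $g\in\cnt{1}_c(\Omega,\R^{n+1})$ one has, cf.\ \cite{All86,DDG},
\begin{equation}\label{e:fv}
 \delta_FV(g)=\int\Bigl(\D_XF\cdot g+F\dv g-\nu\cdot\D g\,\nabla_\nu F\Bigr)\ud\|V\| ,
\end{equation}
where $F$ and its derivatives are evaluated at $(X,\nu)$. The sign of $\nu$ is irrelevant, and $F$ needs to be defined only near $\spt\|V\|$. If $\delta_FV=0$ and $\Psi$ is a diffeomorphism, then $\Psi_\#V$ is stationary for the integrand $G$ defined by
\begin{equation}\label{e:push}
 G(\Psi(X),\nu)=F\bigl(X,\D\Psi(X)^{T}\nu\bigr)\big/|\det\D\Psi(X)| .
\end{equation}
\end{para}

\begin{theorem}[{cf.\ \cite[Theorem 1.1]{DGPR}}]\label{t:DGPR}
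Suppose $\mathcal K$ is a compact convex set of $(n+1)\times(n+1)$ matrices, all of rank at least $n$. There is $C<\infty$ with the following property. If $M\subseteq\R^{n+1}$ is a Borel set with $\HM^n(M)<\infty$, $\theta\ge0$ is $\HM^n\restrict M$ summable, $B:M\to\mathcal K$ is a Borel map, and the row-wise divergence of $B\,\theta\,\HM^n\restrict M$ is a finite measure, then
\[
 \int_M\theta\ud\HM^n\le C\,\HM^n(M)^{1/n}\,\bigl|\dv(B\,\theta\,\HM^n\restrict M)\bigr|(\R^{n+1}) .
\]
\end{theorem}

\begin{lemma}\label{l:density}
For each smooth uniformly convex norm $\phi$ there are positive numbers $\varepsilon,c,C$ with the following property. Suppose $V\in\IV_n(\Omega)$, $\delta_FV=0$, and
\[
 |F-\phi|+|\nabla_\nu F-\nabla\phi|\le\varepsilon,\qquad|\D_XF|\le1\qquad\text{on }\spt\|V\|\times\mathbb S^n .
\]
Then
\begin{equation}\label{e:FK}
 \int\psi\ud\|V\|\le C\,\|V\|(\{\psi>0\})^{1/n}\int\bigl(|\nabla^V\psi|+\psi\bigr)\ud\|V\|\qquad\text{for }0\le\psi\in\cnt{1}_c(\Omega),
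\end{equation}
and $\|V\|(\U(X,s))\ge cs^n$ whenever $X\in\spt\|V\|$, $s\le1$ and $\U(X,s)\subseteq\Omega$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{DDG}, the convex hull of the matrices $\phi(\nu)I-\nu\otimes\nabla\phi(\nu)$, $\nu\in\mathbb S^n$, consists of matrices of rank at least $n$. So does a small closed convex neighbourhood $\mathcal K$ of this hull. For small $\varepsilon$ the matrix $B=FI-\nu\otimes\nabla_\nu F$ lies in $\mathcal K$. Since $B\nu=0$, formula \eqref{e:fv} gives $|\dv(B\psi\|V\|)|\le C(|\nabla^V\psi|+\psi)\|V\|$. As the multiplicity is at least one, \eqref{e:FK} follows from \ref{t:DGPR}. With radial cut-off functions we infer that $v(s)=\|V\|(\U(X,s))$ satisfies $v\le Cv^{1/n}(v'+v)$ for almost all $s$. Hence $(v^{1/n})'\ge1/(2nC)$ as long as $Cv^{1/n}\le1/2$, which gives the lower bound.
\end{proof}

We also need Allard's strong constancy lemma, whose proof we recall.

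\begin{lemma}[{cf.\ \cite{All86} and \cite[Lemma 4.3]{DDG}}]\label{l:SC}
Suppose $\mathsf m_k$ are non-negative Radon measures of bounded mass on a ball of $\R^n$, $\varepsilon_k\to0$, $0\le\Lambda<\infty$, and
\[
 \Bigl|\int\dv Y\ud\mathsf m_k\Bigr|\le\varepsilon_k\sup|\D Y|+\Lambda\sup|Y|\qquad\text{for }Y\in\cnt{1}_c .
\]
Then a subsequence converges, in total variation on compact sets, to a summable function. This function is constant if $\Lambda=0$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem $\nabla\mathsf m_k=\dv R_k+R_k'$, where the measures $R_k$ tend to zero in mass and the measures $R'_k$ have bounded mass. After multiplication by a cut-off function we may assume that all these measures are supported in a fixed compact set. Then $\mathsf m_k=f_k+g_k$ with $f_k=\Delta^{-1}\dv R'_k$ and $g_k=\Delta^{-1}\dv\dv R_k$. Along a subsequence $f_k$ converges in $L^1_{\rm loc}$. Let $\tilde f_k,\tilde g_k$ be mollifications at arbitrary scales tending to zero. Then $\tilde g_k\to0$ as distributions and, by the weak $(1,1)$ estimate for singular integrals, in measure. Since $\tilde g_k\ge-\tilde f_k$, the negative parts of $\tilde g_k$ tend to zero in $L^1_{\rm loc}$, and hence so do the $\tilde g_k$. The scales being arbitrary, $g_k\to0$ locally in total variation. If $\Lambda=0$, the limit of the original measures has zero gradient.
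\end{proof}

\subsection*{Configurations at a Lebesgue point}

\begin{para}\label{p:setup}
From now on $F$ is an elliptic integrand on $\Omega$, $V\in\IV_n(\Omega)$ and $\delta_FV=0$. Lemma \ref{l:density} applies near each point after a magnification. Therefore $\HM^n\restrict\spt\|V\|$ is absolutely continuous with respect to $\|V\|$, and \emph{$\HM^n$ almost every point of $\spt\|V\|$ is a Lebesgue point.}

We fix a Lebesgue point, of multiplicity $Q$, and move it to the origin. Put $\phi=F(0,\cdot)$. By a linear change of coordinates we arrange that the tangent plane is $\R^n\times\{0\}$ and that $\nabla\phi(e)$ is parallel to $e$. After multiplying $F$ by a constant and changing the variable $x$ linearly we have
\[
 \phi(e)=1,\qquad\nabla\phi(e)=e,\qquad\D^2\phi(e)|_{\R^n\times\R^n}=I .
\]
By the lower density bound, $|y|=o(|x|)$ on $\spt\|V\|$ near the origin. We restrict $V$ to a small set $\U_s\times(-s,s)$ and regard it as a stationary varifold in $\Cy_s$. Let $V_r$ be the image of $V$ under $X\mapsto X/r$; it is stationary for $F_r(X,\nu)=F(rX,\nu)$. A \emph{solution} is a smooth function whose graph is stationary for the integrand under consideration.
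\end{para}

\begin{definition}\label{d:conf}
A \emph{configuration} consists of numbers $0<r\le\kappa\le\kappa_0$ and $0<h\le h_0$ and of a solution $u:\U_1\to\R$ for $F_r$ such that
\[
 \|u\|_{\cnt{4}(\U_1)}\le\kappa\qquad\text{and}\qquad|y-u(x)|\le h\quad\text{on }\spt\|V_r\|\cap\Cy_1 .
\]
We always write $L=\log(1/h)$ and $\eta=L^{-2}$. The \emph{mean height} of $V_r$ over $u$ in $\U_\rho$ is
\[
 \A(u,\rho)=\sup\Bigl\{\int\psi(x)\,(y-u(x))\ud\|V_r\|:\psi\in\cnt{1}_c(\U_\rho),\ |\nabla\psi|\le1\Bigr\}.
\]
\end{definition}

The positive numbers $\kappa_0$ and $h_0$ depend on $V$ and $F$ and will be decreased finitely many times. Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $n$, $Q$ and $F$. In particular $\|V_r\|(\Cy_\rho)\le C\rho^n$ for $\rho\le1$, and $\A(u,1)\le Ch$.

\begin{para}\label{p:solution}
The Euler--Lagrange operator of $F_r$ on graphs is a smooth map $\cnt{3,1/2}(\overline\U_1)\to\cnt{1,1/2}(\overline\U_1)$ which depends smoothly on $r$, including $r=0$. For $r=0$ it annihilates constants, and its linearisation at $0$ is the Laplacian. The implicit function theorem thus provides a smooth map $\mathcal S(r,g)$, defined for small $r$ and small $g\in\cnt{3,1/2}(\partial\U_1)$, whose value is the unique small solution with boundary values $g$. We may assume that its derivatives up to order four are bounded. By scaling, the same holds uniformly on the balls $\U_\rho$ with $1/2\le\rho\le1$.
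\end{para}

\subsection*{Coordinates adapted to a minimal foliation}

\begin{para}\label{p:chart}
Consider a configuration. We use the classical construction of a field of extremals. The solutions $u^s=\mathcal S(r,u|_{\partial\U_1}+s)$ satisfy $u^0=u$, and $u^s(x)-s$ is $O(\kappa)$ in $\cnt{3}$ as a function of $(x,s)$. Put $j=\partial_su^s|_{s=0}$, define $z(x,y)$ by $y=u^{z}(x)$, and let
\[
 \xi(X)=\nabla_\nu F_r(X,\nabla z(X)).
\]
Then $\xi-e$ is $O(\kappa)$ in $\cnt{2}$, and $\dv\xi=0$ because all level sets of $z$ are stationary. Let $\Pi(X)$ be the $x$-coordinate of the point where the integral curve of $\xi$ through $X$ meets the graph of $u$. The map $\Psi=(\Pi,z)$ is a diffeomorphism of an open set onto $\U_{1-\eta}\times(-3h,3h)$, and it differs from the identity by $O(\kappa)$ in $\cnt{2}$. Its domain contains $\spt\|V_r\|\cap\Cy_{1-2\eta}$, and there
\begin{equation}\label{e:compare}
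 \Pi=x+O(h),\qquad y-u(x)=j(\Pi)\,z+O(h^2),\qquad\tfrac12|z|\le|y-u(x)|\le2|z| .
\end{equation}

The contraction of the volume form with $\xi$ is closed and is annihilated by $\xi$, so it is the pull-back under $\Pi$ of an $n$-form on $\U_{1-\eta}$. Taking the exterior product with $\mathrm dz$ we find a positive function $f$ such that
\[
 F_r(X,\nabla z)=\xi\cdot\nabla z=f(\Pi)\det\D\Psi .
\]
Moreover $\D\Psi\,\xi=(\xi\cdot\nabla z)e$. We denote the new coordinates by $(x,z)$. The integrand $G$ of \eqref{e:push} then satisfies
\begin{equation}\label{e:normal}
 G(x,z,e)=f(x),\qquad\nabla_\nu G(x,z,e)=f(x)\,e .
\end{equation}
For $|\nu|=1$ the functions $G-\phi$ and $\D_{(x,z)}G$ are $O(\kappa)$, together with their derivatives in $\nu$. Let $a(x)$ be the restriction of $\D^2_\nu G(x,0,e)$ to $\R^n\times\R^n$. On the graph of $u$ we have $\nabla z=(-\D u,1)/j$ and $\det\D\Psi=1/j$, and $\nabla\Pi_i-e_i$ is parallel to $\nabla z$. Hence
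\begin{equation}\label{e:a}
 a=j^2\,\D_\nu^2F_r\bigl((x,u),(-\D u,1)\bigr)\big|_{\R^n\times\R^n},\qquad\|a-I\|_{\cnt{3}}\le C\kappa .
\end{equation}
By \eqref{e:normal}, the $G$-area of a graph $z=v(x)$ is $\int(f+\frac12a\nabla v\cdot\nabla v)$ up to cubic terms. Therefore $\dv(a\nabla v)=0$ holds if and only if $jv$ solves the linearisation at $u$ of the Euler--Lagrange equation of $F_r$.
\end{para}

\begin{para}\label{p:measures}
The varifold $\Psi_\#V_r$ is $G$-stationary in $\Cy_{1-\eta}$, is supported in $\{|z|\le2h\}$, and satisfies the hypotheses of \ref{l:density}. Let $\mu$ be its weight, so that $\mu(\Cy_\rho)\le C\rho^n$ for $h\le\rho\le1-\eta$. We write its unit normal as
\[
 \nu=(-p,\nu_e),\qquad\nu_e\ge0,
\]
and call $p$ the \emph{tilt}. Note that $0\le1-\nu_e\le|p|^2$. For $g\in\cnt{1}(\R)$ let $N_g(x)$ be the sum of $g(z)$ over the points $(x,z)$ of the underlying rectifiable set, counted with multiplicity. By the area formula $N_g\LM^n$ is the projection of $g(z)\nu_e\,\mu$ to $\R^n$. We write $N$ for $N_g$ when $g=1$, and $Z$ when $g(z)=z$. The function $N$ takes \emph{integer values}. For small $\kappa_0$ and $h_0$ the number $\bar Q=\int N\varrho_{1/2}\ud\LM^n$ satisfies $|\bar Q-Q|\le1/8$. We define two measures on $\U_{1-\eta}$ by
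\[
 m(A)=\int_{A\times\R}|p|^2\ud\mu,\qquad q(A)=\int_{A\times\R}|p|^3\ud\mu+\int_A|N-Q|\ud\LM^n .
\]
The projection of $\mu$ is at most $N\LM^n+m$.
\end{para}

\begin{lemma}[First variation identities]\label{l:identities}
There is a vector $b=ap+O(|p|^2+h|p|)$ with $b\cdot p\ge c|p|^2$ such that, for $\psi\in\cnt{1}_c(\Cy_{1-\eta})$, $Y\in\cnt{1}_c(\U_{1-\eta},\R^n)$ and $g\in\cnt{1}(\R)$,
\begin{gather}
 \Bigl|\int\bigl((b\cdot p)\,\partial_z\psi+\nu_e\,b\cdot\nabla_x\psi\bigr)\ud\mu\Bigr|\le C\kappa\int|\psi|\,|p|^2\ud\mu,\label{e:outer}\\
 \Bigl|\int N_g\dv Y\ud\LM^n+\int g'\,p\cdot Y\ud\mu\Bigr|\le C\int\bigl(|g|\,|\D Y|+(|g|+|g'|)|Y|\bigr)|p|^2\ud\mu,\label{e:parts}\\
 \Bigl|\int\bigl(\tfrac12(ap\cdot p)\dv Y-p\cdot\D Y\,ap\bigr)\ud\mu\Bigr|\le C\!\int(|\D Y|+|Y|)\ud q+C\!\int(h|\D Y|+\kappa|Y|)\ud m.\label{e:inner}
\end{gather}
\end{lemma}

\begin{proof}
Write $G=f\nu_e+E$ and $\nabla_\nu G=(-b,G_e)$. Taylor expansion about $\nu=e$, using \eqref{e:normal} and $\D^2_\nu G(e)e=0$, gives the expansion of $b$ and
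\[
 E=\tfrac12ap\cdot p+O(|p|^3+h|p|^2),\qquad|\D_{(x,z)}E|\le C\kappa|p|^2,\qquad G_e=f+O(|p|^2).
\]
Convexity gives $G_e\le f$, and uniform convexity gives $E\ge c|p|^2$. By Euler's identity $b\cdot p=G-\nu_eG_e\ge E$. Formula \eqref{e:fv} for the field $\psi e$ now yields \eqref{e:outer}. For a horizontal field $W(x,z)$ it reads
\[
 \int\Bigl(\nu_e\dv_x(fW)+G_e\,p\cdot\partial_zW+E\dv_xW-p\cdot\D_xW\,b+\nabla_xE\cdot W\Bigr)\ud\mu=0 .
\]
The choice $W=g(z)Y/f$ gives \eqref{e:parts}. The choice $W=Y$ gives \eqref{e:inner}, since the integral of the first term is then $\int(N-Q)\dv(fY)\ud\LM^n$.
\end{proof}

\begin{lemma}[Basic estimates]\label{l:basic}
Let $\U(x_0,s)\subseteq\U_{1-\eta}$.
\begin{enumerate}
\item\label{i:cacc} $\int\zeta^2|p|^2\ud\mu\le C\int|\nabla\zeta|^2z^2\ud\mu$ for $\zeta\in\cnt{1}_c(\U_{1-\eta})$. In particular $m(\U_{1-2\eta})\le CL^4h^2$.
\item\label{i:sup} If $(x_0,z_0)\in\spt\mu$, then $z_0^2\le Cs^{-n}\int_{\Cy(x_0,s)}z^2\ud\mu$.
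\item\label{i:const} If $\psi\in\cnt{1}_c(\U(x_0,s))$ has integral zero, then $|\int N\psi\ud\LM^n|\le Cs\sup|\nabla\psi|\,m(\U(x_0,s))$. In particular $|\int(N-\bar Q)\psi\ud\LM^n|\le CL^4h^2\sup|\nabla\psi|$ for all $\psi\in\cnt{1}_c(\U_{1-2\eta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\ge0$ and use smooth approximations of $\zeta^2(z-k)_+$ in \eqref{e:outer}. As $|z|\le2h$, the right side can be absorbed, and we obtain
\[
 \int_{\{z>k\}}\zeta^2|p|^2\ud\mu\le C\int|\nabla\zeta|^2(z-k)_+^2\ud\mu .
\]
The same holds for $-z$, whence \ref{i:cacc}. The tangential gradient of $z$ has length $|p|$. For $K>0$ let $I_i$ be the integral of $(z-K+2^{-i}K)_+^2$ over $\Cy(x_0,(1+2^{-i})s/2)$. Applying \eqref{e:FK} to $\zeta^2(z-k)^2_+$ and using the last inequality we get $I_{i+1}\le C2^is^{-1}(4^iK^{-2}I_i)^{1/n}I_i$. Thus $I_i\to0$ if $I_0\le cK^2s^n$, which proves \ref{i:sup}. For \ref{i:const}, Bogovski\u{\i}'s formula \cite{Bog} gives $Y\in\cnt{1}_c(\U(x_0,s),\R^n)$ with $\dv Y=\psi$ and $|\D Y|\le Cs\sup|\nabla\psi|$; use it in \eqref{e:parts} with $g=1$. The last assertion follows on replacing $\psi$ by $\psi-\varrho_{1/2}\int\psi$.
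\end{proof}

\section{Flatness of infinite order}\label{s:flat}

The goal of this section is to construct the sequence of approximating solutions described in \ref{l:sequence}, and to deduce Theorem \ref{t:flat} from it.

\begin{para}
Put $J=j\,(1+|\D u|^2)^{1/2}$. In the coordinates of \ref{p:chart} the measure $\|V_r\|$ has density $(1+|\D u|^2)^{1/2}+O(h+|p|)$ with respect to $\mu$. Let $\psi\in\cnt{1}_c(\U_{1-3\eta})$, and let $v$ be a function with $|v|+|\nabla v|\le L^Ch$ within distance $\eta$ of $\spt\psi$. From \eqref{e:compare} and \ref{l:basic}\ref{i:cacc} we get
\begin{equation}\label{e:convert}
 \int\psi\,(y-u-jv)\ud\|V_r\|=\int\psi J\,(Z-Nv)\ud\LM^n+O\bigl(L^Ch^2\|\psi\|_{\cnt{1}}\bigr).
\end{equation}
\end{para}

\begin{lemma}[Centring]\label{l:centre}
For each configuration there is a solution $\tilde u$ on $\U_{1-7\eta}$ such that
\[
 \A(\tilde u,1-7\eta)\le L^Ch^2\qquad\text{and}\qquad|\D^l(\tilde u-u)|\le L^{C_l}\bigl(\A(u,1)+h^2\bigr)\quad\text{for all }l\ge0 .
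\]
\end{lemma}

\begin{proof}
Write $\A=\A(u,1)$ and $\mathcal D=\dv(a\nabla\,\cdot\,)$. Let $\zeta\in\cnt{2}_c(\U_{1-2\eta})$. We combine \eqref{e:outer} for $\psi=\zeta$ with \eqref{e:parts} for $g(z)=z$ and $Y=a\nabla\zeta$, and obtain
\begin{equation}\label{e:Zeq}
 \Bigl|\int Z\,\mathcal D\zeta\ud\LM^n\Bigr|\le L^Ch^2\|\zeta\|_{\cnt{2}} .
\end{equation}
Let $\mathcal G$ be the inverse of $\mathcal D$ on $\U_{1-2\eta}$ with zero boundary values. Let $\chi\in\cnt{\infty}_c(\U_{1-3\eta})$ be a standard cut-off function equal to one on $\U_{1-4\eta}$. For $\psi\in\cnt{1}_c(\U_{1-5\eta})$ put $\mathcal R\psi=\mathcal D(\chi\,\mathcal G\psi)-\psi$. This function is supported in $\spt\nabla\chi$, near which $\mathcal D\mathcal G\psi=0$. By interior estimates $\|\mathcal R\psi\|_{\cnt{1}}\le L^C\|\psi\|_{L^2}$. In view of \eqref{e:convert} with $v=0$, the formula
\[
 \bar Q\int v\psi\ud\LM^n=-\int Z\,\mathcal R\psi\ud\LM^n
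\]
therefore defines $v\in L^2(\U_{1-5\eta})$ of norm at most $L^C(\A+h^2)$. If $\psi=\mathcal D\zeta$ with $\zeta\in\cnt{\infty}_c(\U_{1-5\eta})$, then $\mathcal R\psi=0$. Hence $\mathcal Dv=0$, and
\[
 \|v\|_{\cnt{3,1/2}(\U_{1-6\eta})}\le L^C(\A+h^2)\le L^Ch .
\]
Since $\|\chi\,\mathcal G\psi\|_{\cnt{2}}\le L^C\|\psi\|_{\cnt{1}}$, inequality \eqref{e:Zeq} gives
\begin{equation}\label{e:Zv}
 \Bigl|\int(Z-\bar Qv)\psi\ud\LM^n\Bigr|\le L^Ch^2\|\psi\|_{\cnt{1}} .
\end{equation}

Let $\tilde u$ be the solution on $\U_{1-6\eta}$ with boundary values $u+jv$ given by \ref{p:solution}. As $jv$ solves the linearised equation, Taylor's formula for $\mathcal S$ yields $|\tilde u-u-jv|\le L^Ch^2$. The bound on the mean height now follows from \eqref{e:convert}, \eqref{e:Zv} and \ref{l:basic}\ref{i:const}. We also obtain the second bound for $l=0$. Interior estimates on balls of radius $\eta$, for the linear equation satisfied by $\tilde u-u$, give it for all $l$.
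\end{proof}

The next lemma is the only place where the condition on the set $\{\theta<Q\}$ is used.

\begin{lemma}[Decay]\label{l:decay}
For each $\varepsilon>0$ there is $\delta>0$ such that every configuration with $r\le\delta$, $h\le\delta$ and $\A(u,1/2)\le\delta h$ satisfies $|y-u(x)|\le\varepsilon h$ on $\spt\|V_r\|\cap\Cy_{1/8}$.
\end{lemma}

\begin{proof}
Consider a sequence of such configurations with $\delta\to0$. By \ref{l:basic}\ref{i:cacc} we have $m(\U_{3/4})\le Ch^2$. By \eqref{e:parts} with $g=1$ and \ref{l:SC}, along a subsequence $N$ converges in $L^1(\U_{1/2})$ to a constant. This constant is an integer, and it equals $Q$ because $|\bar Q-Q|\le1/8$. The same argument with $g(z)=2+z/h$, for which $\Lambda=C$, shows that along a subsequence $Z/h$ converges in $L^1(\U_{1/2})$. The limit is zero by \eqref{e:convert} and the assumption on the mean height.

Let $A$ be the set of $x\in\U_{1/2}$ such that $N(x)=Q$ and no point of multiplicity less than $Q$ lies over $x$. Since $r\to0$ and the origin is a Lebesgue point, $\LM^n(\U_{1/2}\setminus A)\to0$. Over $x\in A$ lies exactly one point, of multiplicity $Q$. Hence
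\[
 \int_{\Cy_{1/2}}z^2\ud\mu\le2h\int_A|Z|\ud\LM^n+4h^2\int_{\U_{1/2}\setminus A}N\ud\LM^n+4h^2m(\U_{1/2})=o(h^2),
\]
and we conclude by \ref{l:basic}\ref{i:sup} and \eqref{e:compare}.
\end{proof}

\begin{lemma}\label{l:sequence}
Let $0<\sigma\le1/100$ and $\vartheta=1/(10n+20)$. After replacing $(V,F)$ by $(V_{r_*},F_{r_*})$ for a small $r_*>0$, there are a number $M_0\ge2$, radii $1=r_0>R_0\ge r_1>R_1\ge\dots$ and solutions $u_{k+1}$ on $\U_{R_k}$ such that the following holds with
\[
 u_0=0,\qquad M_k=(1+\sigma)^kM_0,\qquad H_k=\exp(-M_k),\qquad d_k=\log(r_k/r_{k+1}),
\]
where, if the zero function is not a solution, $u_0$ stands for the solution $\mathcal S(r_*,0)$.
\begin{enumerate}
\item\label{s:height} $r_k\ge H_k^\vartheta$, and $|y-u_k(x)|\le H_k$ on $\spt\|V\|\cap\Cy_{r_k}$.
\item\label{s:diff} $R_k\ge(1-CM_k^{-2})r_k$, and $|\D^l(u_{k+1}-u_k)|\le M_k^{C_l}r_k^{-l}H_k$ on $\U_{R_k}$ for all $l\ge0$.
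\item\label{s:next} $|u_{k+2}-u_{k+1}|\le H_{k+2}$ on $\U_{r_{k+2}}$.
\item\label{s:touch} If $r_{k+1}<R_k$, there is $(x,y)\in\spt\|V\|$ with $|x|=r_{k+1}$ and $|y-u_{k+1}(x)|\ge H_{k+1}$.
\item\label{s:alt} Either the origin is a regular point, or $r_k\to0$ and $d_k=o(M_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\varepsilon\le1/8$ with $4\log8\le\vartheta\log(1/\varepsilon)$, and let $\delta$ be given by \ref{l:decay}. We choose $M_0$ large and then $r_*\le\delta$ small. By Schauder theory $u_0=\mathcal S(r_*,0)$ is smooth on $\overline\U_1$ and tends to zero in $\cnt{4}$ as $r_*\to0$. So we may assume that $\|u_0\|_{\cnt{4}}\le H_0$ and that \ref{s:height} holds for $k=0$.

Note that \ref{s:height} and \ref{s:diff} imply $\|u_{k+1}-u_k\|_{\cnt{4}}\le H_k^{1/2}$. Thus all $u_k$ will be as small in $\cnt{4}$ as we wish. As the origin belongs to $\spt\|V\|$, magnifying a ball $\U_\rho$ on which $|y-u_k|\le H$ gives a configuration with $h=H/\rho$, provided this number is small. The magnification multiplies the mean height by $\rho^{-n-2}$.

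Suppose $r_k$ and $u_k$ have been constructed. We apply \ref{l:centre} on $\U_{r_k}$ with $h=H_k/r_k$, so that $M_k/2\le L\le M_k$. This gives $R_k=(1-7\eta)r_k$ and $u_{k+1}$ satisfying \ref{s:diff} and, before magnification,
\begin{equation}\label{e:mean}
 \A(u_{k+1},R_k)\le M_k^CH_k^2 .
\end{equation}
Let $r_{k+1}$ be the largest radius not exceeding $R_k$ such that $|y-u_{k+1}|\le H_{k+1}$ on $\spt\|V\|\cap\Cy_{r_{k+1}}$. Then \ref{s:touch} holds.

To bound $r_{k+1}$ from below, put $\rho_i=8^{-i}r_k/2$ and $K_i=\varepsilon^iM_k^CH_k$, with $C$ such that $|y-u_{k+1}|\le K_0$ over $\U_{\rho_0}$. Suppose that $|y-u_{k+1}|\le K_i$ over $\U_{\rho_i}$ and that $K_i>H_{k+1}$. Then $i\log(1/\varepsilon)\le2\sigma M_k$, and so
\begin{equation}\label{e:steps}
 \log(r_k/\rho_{i+1})\le\log16+\frac{2\log8}{\log(1/\varepsilon)}\,\sigma M_k\le\vartheta\sigma M_k .
\end{equation}
In particular $\rho_{i+1}\ge H_{k+1}^\vartheta$. After magnifying $\U_{\rho_i}$ the height is at most $K_i/\rho_i\le K_0/\rho_0\le\delta$. By \eqref{e:mean} the mean height is at most $\rho_i^{-n-2}M_k^CH_k^2\le H_k^{3/2}\le\delta K_i/\rho_i$. Hence \ref{l:decay} gives $|y-u_{k+1}|\le K_{i+1}$ over $\U_{\rho_{i+1}}$. We continue until $K_{i+1}\le H_{k+1}$. Then $r_{k+1}\ge\rho_{i+1}$, which proves \ref{s:height} for $k+1$.

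By \eqref{e:mean} and \ref{l:centre}, the next correction satisfies $|u_{k+2}-u_{k+1}|\le M_k^Cr_{k+1}^{-n-1}H_k^2\le H_k^{3/2}$. This gives \ref{s:next}.

If $r_k\to0$, then for any smaller $\varepsilon$ the above argument applies for all large $k$, and the first inequality of \eqref{e:steps} shows $d_k=o(M_k)$. Otherwise the $u_k$ converge in $\cnt{4}$ on a fixed ball to a solution, whose graph $\Sigma$ contains $\spt\|V\|$ near the origin. For fields $g$ tangent to $\Sigma$, formula \eqref{e:fv} becomes $\int_\Sigma\theta\dv_\Sigma(Fg)\ud\HM^n=0$. So $\theta$ is constant and the origin is regular.
\end{proof}

\subsection*{Proof of Theorem \ref{t:flat}}

The first assertion was noted in \ref{p:setup}. For the second we may assume that the second alternative of \ref{l:sequence}\ref{s:alt} holds. Then $\log(1/r_{k+1})=o(M_k)$. Fix $l$. By \ref{l:sequence}\ref{s:diff} we have $\|u_{k+1}-u_k\|_{\cnt{l+1}(\U_{R_k})}\le H_k^{1/2}$ for large $k$. Hence the norms $\|u_k\|_{\cnt{l+1}(\U_{r_k})}$ are bounded, and the Taylor polynomials of degree $l$ of $u_k$ at $0$ converge to a polynomial $P_l$ with error $O(H_k^{1/2})$. If $(x,y)\in\spt\|V\|$ and $r_{k+1}\le|x|<r_k$, then
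\[
 |y-P_l(x)|\le H_k+O\bigl(H_k^{1/2}+|x|^{l+1}\bigr)=O(|x|^{l+1}).
\]
By Borel's lemma there is a smooth function whose Taylor polynomials are the $P_l$. We let $\Sigma$ be its graph. \qed

\begin{remark}\label{r:slope}
Since the tangent plane is horizontal, $P_1=0$. Thus $|u_k(0)|+|\D u_k(0)|=O(H_k^{1/2})$ in the second alternative of \ref{l:sequence}\ref{s:alt}.
\end{remark}

\section{Necks and directional tilt}\label{s:necks}

From now on $n=2$. The goal of this section is Theorem \ref{t:necks}. We consider a configuration in the coordinates of \ref{p:chart} and write
\[
 m_\lambda(A)=\int_{(A\times\R)\cap\{|p|>\lambda\}}|p|^2\ud\mu,\qquad\ell(\lambda)=\sqrt{\log(1/\lambda)} .
\]
We begin with a reverse H\"older inequality with a logarithmic loss. The exact power of the logarithm will matter.

\begin{lemma}\label{l:RH}
For each $\Lambda<\infty$ there is $C_\Lambda<\infty$ such that, if $0<\lambda\le1/C_\Lambda$, $\U(x,4s)\subseteq\U_{1-\eta}$,
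\[
 m(\U(x,4s))\le\Lambda\lambda^2s^2\qquad\text{and}\qquad\mu(\Cy(x,4s))\le\Lambda s^2,
\]
then $m(\U(x,s))\le C_\Lambda\,\lambda\,\ell(\lambda)\int_{\Cy(x,2s)}|p|\ud\mu$.
\end{lemma}

\begin{proof}
The inequalities \eqref{e:outer} and \eqref{e:parts} and the lower density bound persist under magnification, so we take $x=0$ and $s=1$. In this proof constants may depend on $\Lambda$.

Let $(x_0,z_0)\in\spt\mu\cap\Cy_2$. For $\lambda\le t\le1$ let $Y_t$ be the smooth field, radial about $x_0$, with $\dv Y_t=(\varrho_t-\varrho_1)(\cdot-x_0)$. It is supported in $\U(x_0,1)$ and satisfies $|Y_t|\le C/(t+|\cdot-x_0|)$ and $|\D Y_t|\le C/t^2$. From \eqref{e:parts} with $g=1$ we get $N*\varrho_t(x_0)\le C$. Hence $\mu(\Cy(x_0,t))\le Ct^2$ for $\lambda\le t\le1$, and therefore
\[
 \int|Y_t|\,|p|\ud\mu\le C\lambda\Bigl(\int|Y_t|^2\ud\mu\Bigr)^{1/2}\le C\lambda\,\ell(\lambda).
\]
Let $K$ be a large constant, $t=K\lambda$ and $w=K\lambda\,\ell(\lambda)$. Choose $0\le g\le1$ equal to one on $[z_0-w,z_0+w]$, supported in $[z_0-2w,z_0+2w]$, with $|g'|\le2/w$. Then \eqref{e:parts} gives
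\[
 |N_g*\varrho_t(x_0)-N_g*\varrho_1(x_0)|\le C/K .
\]
The lower density bound on the ball of radius $t/2$ about $(x_0,z_0)$ gives $N_g*\varrho_t(x_0)\ge c-C/K^2$. Fixing $K$ large we conclude that $\mu(\Cy_3\cap\{|z-z_0|\le2w\})\ge c$.

As $\mu(\Cy_3)\le\Lambda$, the heights of all points of $\spt\mu\cap\Cy_2$ are thus covered by at most $C$ intervals of length $10w$. So there is $g\in\cnt{1}(\R)$ with $|g|\le Cw$ and $g'=1$ at all these heights. Let $0\le\zeta\in\cnt{1}_c(\U_2)$ be a standard cut-off function equal to one on $\U_1$. Then \eqref{e:outer} with $\psi=\zeta g$ yields
\[
 c\int\zeta|p|^2\ud\mu\le Cw\int_{\Cy_2}|p|\ud\mu+Cw\int\zeta|p|^2\ud\mu .
\]
For small $\lambda$ the last term is absorbed.
\end{proof}

\begin{para}\label{p:stop}
Let $0<\lambda_*\le1/2$ be a small constant, fixed in the next proof. For $h^{1/4}\le\lambda\le\lambda_*$ and $x\in\U_{1-3\eta}$ define the \emph{stopping radius}
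\[
 s_\lambda(x)=\sup\Bigl(\{0\}\cup\bigl\{s:0<s\le h^{1/2},\ m(\U(x,s))>\pi\lambda^2s^2\bigr\}\Bigr).
\]
By \ref{l:basic}\ref{i:cacc} we have $s_\lambda(x)\le CL^2h^{3/4}\le10^{-3}h^{1/2}$.

By the area formula, $m_\lambda$ is the sum of a singular measure, coming from $\{\nu_e=0\}$, and of a measure whose density is at each point either zero or greater than $\lambda^2$. Consequently
\begin{equation}\label{e:dens}
 \lim_{s\to0^+}m_\lambda(\U(x,s))/(\pi s^2)>\lambda^2\qquad\text{for }m_\lambda\text{ almost all }x .
\end{equation}
In particular $m_\lambda(\{s_\lambda=0\})=0$.
\end{para}

\begin{lemma}\label{l:stop}
We have $N=Q$ almost everywhere on $\{s_\lambda=0\}$. If $s=s_\lambda(x)>0$, then
\begin{gather}
 m(\U(x,Ks))\le\pi\lambda^2K^2s^2\quad\text{for }1<K\le100,\qquad\mu(\Cy(x,100s))\le Cs^2,\label{e:stop1}\\
 \lambda^2s^2\le m_{c\lambda}(\U(x,s)),\label{e:stop2}\\
 \lambda^2s^2\le C\lambda\,\ell(\lambda)\int_{\Cy(x,2s)\cap\{|p|>c\lambda/\ell(\lambda)\}}|p|\ud\mu .\label{e:stop3}
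\end{gather}
\end{lemma}

\begin{proof}
We claim that $|N*\varrho_t(x)-Q|<1/4$ for $s_\lambda(x)<t\le h^{1/2}/4$. At $t=h^{1/2}/4$ this follows from \ref{l:basic}\ref{i:const}, because $|\nabla\varrho_t|\le Ch^{-3/2}$. If the claim fails, then $|N*\varrho_t(x)-Q|=1/4$ for some $t$ in this range. We have $m(\U(x,4t))\le16\pi\lambda_*^2t^2$. So \ref{l:basic}\ref{i:const} gives $N*\varrho_{4t}(x)\le C$, and the mean of $N$ over $\U(x,2t)$ is bounded. By \eqref{e:parts} and \ref{l:SC}, the mean oscillation of $N$ on $\U(x,t)$ is then as small as we wish, provided $\lambda_*$ is small. Since $N$ takes integer values, $N*\varrho_t(x)$ is within $1/8$ of an integer, a contradiction.

The claim gives the first assertion at Lebesgue points of $N$. Together with the definition of $s_\lambda$ it gives \eqref{e:stop1}. We also have $m(\U(x,s))\ge\pi\lambda^2s^2$, and for small $\lambda_*$ Lemma \ref{l:RH} applies to this disc. By the mass bound in \eqref{e:stop1}, for small $c$ the sets $\{|p|\le c\lambda\}$ and $\{|p|\le c\lambda/\ell(\lambda)\}$ contribute at most $\lambda^2s^2$ to $m(\U(x,s))$ and to the right side in \ref{l:RH}, respectively. This proves \eqref{e:stop2} and \eqref{e:stop3}.
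\end{proof}

\begin{para}
If $s=s_{\lambda_*}(x)>0$, then \eqref{e:stop1} and \eqref{e:stop2} give
\begin{equation}\label{e:count}
 \int_{\U(x,5s)}|N-Q|\ud\LM^2\le Cs^2\le C\int_{\Cy(x,s)}|p|^3\ud\mu .
\end{equation}
By Vitali's covering lemma it follows that
\begin{equation}\label{e:qm}
 q(\U_\rho)\le C\,m(\U_{\rho+h^{1/2}})\qquad\text{for }\rho\le1-3\eta .
\end{equation}
\end{para}

\begin{theorem}\label{t:necks}
If $\kappa_0$ is small enough, then for each $\varepsilon>0$ there are $0<\gamma\le1/2$ and $h_\varepsilon>0$ with the following property. Consider a configuration with $h\le h_\varepsilon$ and suppose
\begin{gather*}
 \zeta:\R^2\to[0,\infty)\text{ is $1$-Lipschitz and vanishes outside }\U_{1-4\eta},\\
 \omega:\R^2\to\mathbb S^1\text{ is a Borel map},\\
 |\omega(x)-\omega(x')|\le h^{1/4}\quad\text{whenever }x\in\spt\zeta\text{ and }|x-x'|\le h^{1/2}.
\end{gather*}
Then
\[
 \int\zeta\ud q\le\varepsilon\int\zeta\,(p\cdot\omega)^2|p|^\gamma\ud\mu+h^{2+\gamma/5}.
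\]
\end{theorem}

\begin{proof}
We use Vitali's covering lemma in the following form. Let $1\le K\le10$ and $A\subseteq\spt\zeta\cap\{s_\lambda>0\}$. Suppose two measures satisfy $\mathsf m'(\U(x,5Ks_\lambda(x)))\le\mathsf m''(\U(x,Ks_\lambda(x)))$ for all $x\in A$. Since $\zeta$ oscillates by at most $h^{1/2}$ on these discs,
\begin{equation}\label{e:vitali}
 \int_A\zeta\ud\mathsf m'\le\int\zeta\ud\mathsf m''+h^{1/2}\,\mathsf m''(\U_{1-3\eta}).
\end{equation}
In each application $\mathsf m''$ will be at most a multiple of $m+q$, with a factor that depends on $\varepsilon$ but not on $h$. By \ref{l:basic}\ref{i:cacc} and \eqref{e:qm}, the last term is then at most $h^{9/4}$ if $h_\varepsilon$ is small. Put
\[
 T(\lambda)=\int\zeta\ud m_\lambda,\qquad I_\gamma=\int\zeta\,|p|^{2+\gamma}\ud\mu,\qquad S_\gamma=\int\zeta\,(p\cdot\omega)^2|p|^\gamma\ud\mu .
\]

\emph{Step 1. There is a constant $C_1$, independent of $\gamma\in(0,1/2]$, such that}
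\begin{equation}\label{e:step1}
 I_\gamma\le C_1\Bigl(S_\gamma+\int\zeta\ud q+L^4h^{2+\gamma/4}\Bigr).
\end{equation}
Let $\delta>0$, and let $0<\delta'<1$ be small in terms of $\delta$. Fix $h^{1/4}\le\lambda\le\lambda_*$. Let $\mathsf n$ be the sum of $q$ and the projection of the measure $(p\cdot\omega)^2\mu\restrict\{|p|>\delta'\lambda\}$. We split $\spt\zeta\cap\{s_\lambda>0\}$ into the set $A_1$ of points $x$ where
\[
 \mathsf n(\U(x,10s))\le\delta'\lambda^2s^2,\qquad s=s_\lambda(x),
\]
and its complement $A_2$. For $x\in A_2$, \eqref{e:stop1} gives $m(\U(x,50s))\le(C/\delta')\,\mathsf n(\U(x,10s))$.

Let $x\in A_1$, and rotate the axes so that $\omega(x)=(1,0)$. By \eqref{e:stop1} and the assumption on $\omega$,
\[
 \int_{\Cy(x,10s)}p_1^2\ud\mu\le C(\delta'+h^{1/2})\lambda^2s^2 .
\]
The integrand on the left of \eqref{e:inner} equals $\frac12|p|^2(\partial_1Y_1-\partial_2Y_2)$ up to an error of at most $C(\kappa|p|^2+|p||p_1|)|\D Y|$. We apply \eqref{e:inner} to the field $(Y_1,-Y_2)$ and obtain
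\[
 \Bigl|\int\dv Y\ud m\Bigr|\le C\bigl(\sqrt{\delta'}+\kappa+h^{1/4}\bigr)\lambda^2s^2\sup|\D Y|\qquad\text{for }Y\in\cnt{1}_c(\U(x,10s),\R^2).
\]
Let $\bar m$ be the mean density of $m$ on $\U(x,5s)$; by \eqref{e:stop1} we have $\bar m\le\lambda^2$. If $\delta'$, $\kappa_0$ and $h_0$ are small in terms of $\delta$, then \ref{l:SC}, applied to the magnifications of $\lambda^{-2}m$, shows that
\[
 |m-\bar m\LM^2|(\U(x,5s))\le\delta\lambda^2s^2 .
\]
By \eqref{e:dens}, the measure $m_{2\lambda}$ is carried by a set on which $m\ge4\lambda^2\LM^2$, and on that set $m\le2|m-\bar m\LM^2|$. With \eqref{e:stop2} we get $m_{2\lambda}(\U(x,5s))\le2\delta\,m_{c\lambda}(\U(x,s))$.

We now apply \eqref{e:vitali} to $A_1$ with $K=1$ and to $A_2$ with $K=10$. This gives
\[
 T(2\lambda)\le2\delta\,T(c\lambda)+\frac{C}{\delta'}\Bigl(\int_{\{|p|>\delta'\lambda\}}\zeta\,(p\cdot\omega)^2\ud\mu+\int\zeta\ud q\Bigr)+2h^{9/4}.
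\]
Multiply by $\gamma\lambda^{\gamma-1}$ and integrate over $h^{1/4}\le\lambda\le\lambda_*$. We may assume $c\le1$. Since $\min\{|p|/2,\lambda_*\}\ge\lambda_*|p|$, Fubini's theorem gives
\[
 \lambda_*I_\gamma-h^{\gamma/4}\int\zeta\ud m\le\frac{2\delta}{c}I_\gamma+\frac{C}{\delta'^2}\Bigl(S_\gamma+\int\zeta\ud q\Bigr)+2h^{9/4}.
\]
The choice $\delta=c\lambda_*/4$ proves \eqref{e:step1}. The restriction on $\kappa_0$ does not depend on $\varepsilon$ or $\gamma$.

\emph{Step 2. For each $\varepsilon'>0$ there is $0<\gamma\le1/2$ such that, for small $h$,}
\begin{equation}\label{e:step2}
 \int\zeta\ud q\le\varepsilon'I_\gamma+Ch^{9/4}.
\end{equation}
Let $0<\lambda_1<\lambda_0\le\lambda_*$ be constants to be chosen in terms of $\varepsilon'$, and assume $h^{1/4}\le\lambda_1$. By \ref{l:stop}, \eqref{e:count} and \eqref{e:vitali},
\begin{equation}\label{e:cubic}
 \int\zeta\ud q\le C\int\zeta|p|^3\ud\mu+h^{9/4}\le C\lambda_0^{1/2}I_\gamma+CT(\lambda_0)+h^{9/4}.
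\end{equation}
For $\lambda_1\le\lambda\le\lambda_0$, the inequalities \eqref{e:stop1}, \eqref{e:stop3} and \eqref{e:vitali} with $K=2$ give
\[
 T(\lambda_0)-h^{9/4}\le T(\lambda)-h^{9/4}\le C\lambda\,\ell(\lambda)\int_{\{|p|>c\lambda/\ell(\lambda)\}}\zeta\,|p|\ud\mu .
\]
Divide by $\lambda\,\ell(\lambda)^2$ and integrate over $\lambda_1\le\lambda\le\lambda_0$. The derivative of $\lambda/\ell(\lambda)$ is at least $1/\ell(\lambda)$. So the integral of $1/\ell(\lambda)$ over those $\lambda\in[\lambda_1,\lambda_0]$ with $c\lambda/\ell(\lambda)<|p|$ is at most $|p|/c$, and it vanishes unless $|p|>\lambda_2:=c\lambda_1/\ell(\lambda_1)$. We obtain
\[
 \bigl(T(\lambda_0)-h^{9/4}\bigr)\log\frac{\log\lambda_1}{\log\lambda_0}\le C\,T(\lambda_2)\le C\lambda_2^{-\gamma}I_\gamma .
\]
We choose first $\lambda_0$ small, then $\lambda_1$ so small that the logarithm on the left is large, and finally $\gamma$ so small that $\lambda_2^{-\gamma}\le2$. Then \eqref{e:cubic} gives \eqref{e:step2}.

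The theorem follows from \eqref{e:step1} and \eqref{e:step2} with $\varepsilon'=\min\{\varepsilon,1\}/(2C_1)$.
\end{proof}

\section{Regularity}\label{s:reg}

In this section we derive a three-circle inequality from Theorem \ref{t:necks} and combine it with Lemma \ref{l:sequence} to prove Theorem \ref{t:main}.

\begin{theorem}[Three circles]\label{t:three}
If $\kappa_0$ and $h_0$ are small enough, there is $0<\beta\le1/10$ with the following property. Consider a configuration and suppose
\begin{gather*}
 |\D u(0)|\le L^{-3},\qquad1\le\tau\le L^2,\qquad0<\rho<1,\qquad\rho^\tau\ge h^\beta,\\
 |y-u(x)|\le h\rho^\tau\quad\text{on }\spt\|V_r\|\cap\Cy_\rho .
\end{gather*}
Then
\[
 |y-u(x)|\le L^Ch\,|x|^{(1-C\kappa-1/L)\tau}\qquad\text{for }(x,y)\in\spt\|V_r\|\text{ with }\rho\le|x|<1 .
\]
\end{theorem}

\begin{proof}
Since $\tau\eta\le1$, the conclusion is trivial for $|x|\ge1-7\eta$, and we assume $\rho<1-7\eta$. We shall use \ref{t:necks} with a constant $\varepsilon$ depending only on $Q$ and $F$, and we set $\beta=\gamma/50$. Note that $\rho\ge h^\beta$.

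We work in the coordinates of \ref{p:chart}. We have $|u(0)|\le h$, so \eqref{e:a} shows that $a(0)=j(0)^2I+O(L^{-3})$. We divide $a$ and $b$ by the constant $j(0)^2$, which does not affect \ref{l:identities}. Then
\[
 |a-I|+|x|\,|\D a|\le C\epsilon,\qquad\text{where }\epsilon=\kappa|x|+L^{-3}.
\]

\emph{The weights.} Radial functions are regarded as functions of $t=\log|x|\in[-L,0]$, and a prime denotes $\mathrm d/\mathrm dt$. With a constant $K$ to be chosen, define
\[
 \lambda(t)=\tau\Bigl(1-K\kappa\exp t-\frac{t+L}{L^2}\Bigr),\qquad w(t)=\exp\Bigl(2\int_t^0\lambda\Bigr),\qquad\hat w(t)=\int_t^0w .
\]
We require $K\kappa_0\le1/4$ and $L\ge4$. Then $\tau/2\le\lambda\le\tau$, and the constants below do not depend on $K$. We have
\begin{equation}\label{e:weights}
 w'=-2\lambda w,\qquad\hat w\le w/\tau,\qquad|x|^{-2(1-K\kappa-1/L)\tau}\le w\le|x|^{-2\tau}.
\end{equation}
Let $\chi$ be the square of a radial cut-off function whose derivative in $t$ is at most $C/\eta$, which equals one for $(1-4\eta)\rho\le|x|\le1-5\eta$ and vanishes unless $(1-5\eta)\rho<|x|<1-4\eta$. Put
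\[
 \alpha=\frac{ax\cdot x}{|x|^2},\qquad P=\frac{ap\cdot x}{\sqrt\alpha\,|x|},\qquad S=\frac{\sqrt\alpha\,z}{|x|}.
\]

\emph{Admissible terms.} We call a term admissible if it is at most $L^Ch^2$ in absolute value. Two kinds of terms will be admissible.

First, on $\spt\chi$ all weights and vector fields used below, and their gradients, are bounded by $L^Ch^{-5\beta}$. Hence every error which without these factors is $O(L^Ch^{2+\gamma/5})$ is admissible. By \ref{l:basic}\ref{i:cacc} this covers the integrals of $h|p|^2$, $h^2|p|$ and $h^2|p|^\gamma$.

Second, the terms in which $\chi$ is differentiated are bounded by $L^C$ times the integral of $w$, over the two transition annuli, against $(S^2+|p|^2)\mu$ and $q$. On the outer annulus $w\le C$, and these terms are admissible by \ref{l:basic}\ref{i:cacc} and \eqref{e:qm}. On the inner annulus $w\le C\rho^{-2\tau}$. By hypothesis $|z|\le2h\rho^\tau$ over $\U_{(1-\eta)\rho}$, and $\mu(\Cy_\rho)\le C\rho^2$. The same two estimates thus give $(m+q)(\U_{(1-3\eta)\rho})\le CL^4h^2\rho^{2\tau}$, and these terms are admissible too.

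We write $\simeq$ for equality up to admissible terms and up to a constant multiple of
\[
 \mathcal E=\int\chi w\ud q+\tau\int\chi\,\epsilon\,wS^2\ud\mu .
\]
By \ref{l:basic}\ref{i:cacc} with $\zeta^2=\chi\epsilon w$ we have
\begin{equation}\label{e:lower}
 \tau^{-1}\int\chi\,\epsilon\,w|p|^2\ud\mu\simeq0 .
\end{equation}

\emph{Three identities.} Use \eqref{e:inner} with $Y=\chi\hat w\,ax/\alpha$. We have $\D(ax/\alpha)=I+O(\epsilon)$ and $(ax/\alpha)\cdot\nabla t=1$. As $n=2$, the terms containing $\hat w\,ap\cdot p$ cancel. In view of \eqref{e:weights} and \eqref{e:lower} there remains
\begin{equation}\label{e:id1}
 2\int\chi wP^2\ud\mu\simeq\int\chi w\,ap\cdot p\ud\mu .
\end{equation}
Next, \eqref{e:outer} with $\psi=\chi wz$ gives
\begin{equation}\label{e:id2}
 \int\chi w\,ap\cdot p\ud\mu\simeq2\int\chi\lambda w\,PS\ud\mu .
\end{equation}
Finally, use \eqref{e:parts} with $g(z)=z^2$ and $Y=\chi\lambda w\,ax/|x|^2$. Since $\dv(ax/|x|^2)=O(\epsilon/|x|^2)$,
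\begin{equation}\label{e:id3}
 2\int\chi\lambda w\,PS\ud\mu\simeq\int\chi\,(2\lambda^2-\lambda')\,wS^2\ud\mu .
\end{equation}
Expanding the square and using \eqref{e:id1}--\eqref{e:id3} we arrive at
\[
 2\int\chi w(P-\lambda S)^2\ud\mu-\int\chi\lambda'wS^2\ud\mu\le C_2\,\mathcal E+L^Ch^2,
\]
where $C_2$ depends only on $Q$ and $F$. We have $-\lambda'=\tau(K\kappa|x|+L^{-2})$. So with $K=C_2$ and $L\ge2C_2$,
\begin{equation}\label{e:carleman}
 2\int\chi w(P-\lambda S)^2\ud\mu+\frac{\tau}{2L^2}\int\chi wS^2\ud\mu\le C_2\int\chi w\ud q+L^Ch^2 .
\end{equation}

\emph{Absorbing the necks.} We apply \ref{t:necks} to $\chi w$ divided by its Lipschitz constant and to $\omega=ax/|ax|$. Near $\spt\chi$ this field has gradient at most $Ch^{-\beta}$, so it is allowed, and $(p\cdot\omega)^2\le2P^2$. With $\varepsilon=1/(2C_2)$ we get
\begin{align*}
 C_2\int\chi w\ud q&\le\int\chi wP^2|p|^\gamma\ud\mu+L^Ch^2\\
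 &\le2\int\chi w(P-\lambda S)^2\ud\mu+2\int\chi w\lambda^2S^2|p|^\gamma\ud\mu+L^Ch^2 .
\end{align*}
The integral containing $S^2|p|^\gamma$ is admissible. Therefore \eqref{e:carleman} yields
\[
 \int\chi\,w\,\frac{z^2}{|x|^2}\ud\mu\le L^Ch^2 .
\]

Let $(x,y)\in\spt\|V_r\|$ with $\rho\le|x|\le1-7\eta$, and let $(x_0,z_0)=\Psi(x,y)$. On $\U(x_0,\eta|x|)$ we have $\chi=1$ and, by \eqref{e:weights}, $w\ge c|x|^{-2(1-K\kappa-1/L)\tau}$. The conclusion follows from \ref{l:basic}\ref{i:sup} on this disc and from \eqref{e:compare}.
\end{proof}

\subsection*{Proof of Theorem \ref{t:main}}

By \ref{p:setup} it is enough to show that the Lebesgue point fixed there is regular. Suppose it is not, and apply \ref{l:sequence} with $\sigma=\beta/10$. Then $r_k\to0$ and $d_k=o(M_k)$. Put $\varepsilon_k=r_k+M_k^{-1}\log M_k$. We claim that for all large $k$
\begin{equation}\label{e:growth}
 d_k\ge k^{-2}\qquad\text{implies}\qquad d_{k+1}\ge(1+\sigma-C\varepsilon_k)\,d_k .
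\end{equation}

Assume $d_k\ge k^{-2}$. By \ref{l:sequence}\ref{s:height} and \ref{s:diff} we have $|y-u_{k+1}|\le M_k^CH_k$ over $\U_{R_k}$, where we may take $M_k^C\ge2$. Magnifying this disc and recalling \ref{r:slope}, we obtain from $u_{k+1}$ a configuration with
\[
 h=M_k^CH_k/R_k,\qquad M_k/2\le L\le M_k,\qquad\kappa=Cr_k,\qquad|\D u(0)|\le L^{-3}.
\]
Set
\[
 \rho=\frac{r_{k+2}}{R_k},\qquad\tau=\frac{M_{k+2}-M_k}{d_k+d_{k+1}}=\frac{\sigma(2+\sigma)M_k}{d_k+d_{k+1}} .
\]
For large $k$ we have $\tau\ge1$ because $d_k=o(M_k)$, and $\tau\le k^2M_k\le L^2$. Moreover
\[
 \rho^\tau\ge(r_{k+2}/r_k)^\tau=H_{k+2}/H_k\ge\exp(-3\sigma M_k)\ge h^\beta .
\]
By \ref{l:sequence}\ref{s:height} and \ref{s:next}, the magnified height over $\U_\rho$ is at most $2H_{k+2}/R_k\le h\rho^\tau$. So Theorem \ref{t:three} applies. Since $\log(r_k/R_k)\le CM_k^{-2}<d_k$, we have $r_{k+1}<R_k$. Evaluating the conclusion of \ref{t:three} at the point given by \ref{l:sequence}\ref{s:touch}, and using $\tau M_k^{-2}\le1$, we find
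\[
 H_{k+1}\le M_k^C\,H_k\exp\bigl(-(1-C\varepsilon_k)\,\tau d_k\bigr).
\]
Taking logarithms and dividing by $\sigma M_k$ gives
\[
 (1-C\varepsilon_k)\,\frac{(2+\sigma)\,d_k}{d_k+d_{k+1}}\le1+C\varepsilon_k ,
\]
which proves \eqref{e:growth}.

Since $r_k\to0$, the series $\sum d_k$ diverges. So there are arbitrarily large $k_0$ with $d_{k_0}\ge k_0^{-2}$. As $\varepsilon_k\to0$, we can choose $k_0$ so that \eqref{e:growth} applies inductively and $d_k$ is increasing for $k\ge k_0$. Then $r_k$ decays at least geometrically, and $\sum\varepsilon_k<\infty$. Using \eqref{e:growth} once more, we see that $d_k/(1+\sigma)^k$ is bounded below by a positive number. This contradicts $d_k=o(M_k)$. \qed

\end{document}
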